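\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
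\newcommand{\sB}{\mathsf B}

\begin{document}
\title[Smooth flat type II blow-up for 3D NLS]{Smooth flat type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation: the optimal range of rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44 (primary), 35Q55, 35B60}

\begin{abstract}
We study radial single-bubble blow-up for the focusing quintic Schr\"odinger equation on $\R^3$. T.~Kim recently found smooth solutions whose scale behaves like $(T-t)^{2L}$, $L\in\mathbb N$. We show that smooth solutions can also concentrate faster than every power, and we determine exactly how fast. Let $\mu$ be smooth, nondecreasing, and vanishing to infinite order at $0$. Then $\lambda(t)=(1+o(1))\mu(T-t)$ is the rate of a smooth radial solution if and only if $\int_0\log\mu>-\infty$. In particular, $\exp(-(T-t)^{-\alpha})$ occurs precisely for $0<\alpha<1$. The obstruction applies to all radial single-bubble $H^1$ solutions, with no monotonicity assumption on the scale or the phase.

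The construction uses a Newton scheme that keeps the radiation away from the origin. The obstruction follows from an iterated Carleman estimate. Both rely on a smoothing estimate around an arbitrary slowly modulated ground state.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the focusing energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^4u=0,\qquad (t,x)\in\R\times\R^3.
\end{equation}
It is locally well-posed in $\dot H^1$ \cite{CW}, and $H^1$ solutions conserve mass and energy. Scaling and phase rotation of the \emph{ground state} $W=(1+|x|^2/3)^{-1/2}$ produce the static solutions
\[
W_{\lambda,\gamma}(x)=\lambda^{-1/2}e^{i\gamma}W(x/\lambda).
\]
The radial dynamics below and at the energy of $W$ were described in \cite{KM,DM}. Above that energy, a solution may blow up while staying bounded in $\dot H^1$. This is called \emph{type II} blow-up.

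Ortoleva and Perelman \cite{OP} constructed solutions that concentrate one copy of $W$ in infinite time. Schmid \cite{Schmid} obtained finite-time concentration at a continuum of power rates, without smoothness. The first smooth examples are due to T.~Kim \cite{Kim}: for each integer $L\ge1$, there are data in $H^\infty_{\rad}=\bigcap_kH^k_{\rad}$ for which $\lambda(t)=(\ell+o(1))(T-t)^{2L}$.

It is natural to ask whether smooth solutions have other rates. For the Calogero--Moser derivative NLS, which has the same formal modulation system, Jeong, Kim, Kim and Kwon \cite{JKKK} proved that a smooth single-bubble rate is either quantized or faster than every power. They asked whether the second case occurs. For \eqref{NLS}, we know of no earlier example of such a rate and of no lower bound on $\lambda$. We give both, and they match.

We call $\mu\in C^\infty([0,1])$ a \emph{flat rate} if it is nondecreasing, positive on $(0,1]$, and $\mu^{(j)}(0)=0$ for all $j\ge0$.

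\begin{thm}[Smooth flat blow-up]\label{thm:A}
Let $\delta^*>0$, and let $\mu$ be a flat rate with
\begin{equation}\label{logint}
\int_0^1\log\mu(t)\,dt>-\infty.
\end{equation}
Then there is $u_0\in H^\infty_{\rad}(\R^3)$ whose solution $u$ has the following properties.
\begin{enumerate}
\item (Finite-time blow-up) The forward lifespan $T$ of $u$ is finite.
\item (Sharp description of the blow-up) There are smooth functions $\lambda(t)>0$ and $\gamma(t)\in\R$ with $\sup_{0\le t<T}\|u(t)-W_{\lambda(t),\gamma(t)}\|_{\dot H^1}<\delta^*$, and a function $u^*$, such that as $t\to T$,
\begin{gather*}
\lambda(t)=(1+o(1))\,\mu(T-t),\\
u(t)\to u^*\ \text{ in }L^2,\qquad u(t)-W_{\lambda(t),\gamma(t)}\to u^*\ \text{ in }\dot H^1.
\end{gather*}
\item (Asymptotic profile) $u^*$ belongs to $H^\infty_{\rad}$ and vanishes for $|x|\le1$.
\end{enumerate}
\end{thm}

\begin{thm}[Universal bound on the rate]\label{thm:B}
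There is $\delta_0>0$ with the following property. Let $T<\infty$, and let $u\in C([0,T);H^1_{\rad})$ be a solution of \eqref{NLS} that is bounded in $H^1$. Suppose that there are $r_0>0$ and continuous functions $\lambda(t)>0$, $\gamma(t)\in\R$, with $\lambda(t)\to0$ as $t\to T$, such that $g=u-W_{\lambda,\gamma}$ satisfies
\begin{equation}\label{tube}
\limsup_{t\to T}\big\||\nabla g(t)|+|x|^{-1}|g(t)|\big\|_{L^2(|x|<r_0)}<\delta_0.
\end{equation}
Then
\[
\int_0^T\log\Big(\sup_{t\le t'<T}\lambda(t')\Big)\,dt>-\infty.
\]
\end{thm}

Condition \eqref{tube} holds whenever $u-W_{\lambda,\gamma}$ converges in $\dot H^1$, however large the limit is. It also holds when $u$ stays in a small tube around the ground states. The two theorems together give the following.

\begin{cor}[Optimal range]
Let $\mu$ be a flat rate. A smooth radial single-bubble solution with $\lambda(t)=(1+o(1))\mu(T-t)$ exists if and only if \eqref{logint} holds. In particular, for $\alpha>0$ and $\beta\in\R$, the rates
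\[
\exp\big(-(T-t)^{-\alpha}\big),\qquad \exp\big(-(T-t)^{-1}|\log(T-t)|^{-\beta}\big)
\]
occur if and only if $\alpha<1$ and $\beta>1$, respectively.
\end{cor}

\subsection{Discussion of the results}

\begin{rem}[Method and novelty]
We take one estimate from \cite{Kim}: the spacetime bound for the flow linearized at a \emph{fixed} ground state, recalled in Proposition~\ref{prop:Kim}. It rests on the absence of embedded eigenvalues \cite{Kim2}. We extend it to a ground state whose scale and phase move slowly but otherwise arbitrarily. The variable used for this extension comes from the factorization of $-\Delta-W^4$, as in \cite{CGNT,Kim2}.

Flat rates are not visible in the finite modulation systems of \cite{Kim}, so our construction is different. Like \cite{OP,Schmid}, we start at the blow-up time and match an inner and an outer expansion. The main new step is the outer solution. Its building block solves some frequencies forward in time and the others backward, a device used for unique continuation in \cite{KPV}. The proof of Theorem~\ref{thm:B} is in the spirit of \cite{EKPV}. Its Carleman inequality comes from a first-order multiplier, as in \cite{Datchev}.
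\end{rem}

\begin{rem}[Comparison with quantized blow-up]
The solutions of \cite{Kim} have a convergent phase and a profile $u^*\approx a|x|^{2L-1}$ of finite regularity. Ours have a smooth profile, and their phase makes infinitely many turns. We do not discuss stability or nonradial solutions. Nor do we prove that every smooth single-bubble rate is either quantized or flat.
\end{rem}

\subsection{Strategy of the proof}
Put $v=ru$ and $\zeta=\lambda^{1/2}e^{i\gamma}$. For $r\gg\lambda$, the bubble contributes the constant $\sqrt3\zeta$ to $v$. As is familiar for zero-energy resonances \cite{AGHH}, it acts on the outer solution as a Neumann condition:
\[
\partial_rv(t,0)\approx0,\qquad v(t,0)\approx\sqrt3\,\zeta(t).
\]
The trace of a free Neumann wave has one-sided time spectrum, so its logarithm is locally integrable \cite{Koosis}. This suggests \eqref{logint}. It is only a heuristic, because the nonlinearity destroys the one-sided spectrum and its effect can be far larger than $\zeta$.

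For Theorem~\ref{thm:A}, we superpose fast Gaussian beams so that the trace has modulus about $\sqrt{3\mu}$. Switching the beams on and off creates an error far from the origin. A Newton scheme removes it, with the $j$-th correction supported in $\{r\ge\rho_j-c_jt\}$, $c_j=(4/3)^j$. Gaining a factor $e^{-\Psi_j}$ costs a distance $\rho_j-\rho_{j+1}\sim\Psi_j/c_j$, and \eqref{logint} says that the total distance is finite (Section~\ref{sec:outer}). We then insert the bubble to all orders in $\mu$ (Section~\ref{sec:profile}) and remove the last error by a contraction (Section~\ref{sec:exact}).

For Theorem~\ref{thm:B}, the smoothing estimate of Section~\ref{sec:smooth} shows that both $v$ and $\partial_rv$ are small near the origin. A Carleman estimate converts the bound $\lambda\le e^{-C\Psi}$ on a time interval of length $\tau$ into an extension, by a distance of order $\Psi\tau$, of the interval on which $v$ is small. If the logarithmic integral diverges, these distances have an infinite sum. Then $u^*=0$, which contradicts mass conservation (Section~\ref{sec:lower}).

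\section{Notation and preliminaries}

\subsection{Notation}
By time reversal, we place the blow-up at $t=0$ and work with $t>0$. We write $f(u)=|u|^4u$, and $f'(u)$ is its real-linear differential. We set $P=i\partial_t+\partial_r^2$, so that \eqref{NLS} reads $Pv+r^{-4}f(v)=0$ for $v=ru$. We fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\eta=(1-\chi)\mathbf 1_{\R^+}$.

The symbol $\|\cdot\|$ denotes the norm of $L^2(\R^+,dr)$. Lebesgue and Sobolev spaces on intervals are one-dimensional. For radial functions vanishing at infinity, we set
\[
\|g\|_X=\|g_r\|,\qquad\|g\|_{\dot H^1}=\|rg_r\|,\qquad\|g\|_Y=\|r^2g_r\|.
\]
Hardy's inequality and Leibniz's rule give
\begin{gather}
\|g\|+\|r^{1/2}g\|_{L^\infty}\lesssim\|g\|_{\dot H^1},\qquad\|g\|_{L^\infty}^2\lesssim\|g\|_{\dot H^1}\|g\|_X,\qquad\|rg\|\lesssim\|g\|_Y,\label{hardy}\\
\|g_1\cdots g_5\|_Y\lesssim\sum_i\|g_i\|_X\prod_{j\ne i}\|g_j\|_{\dot H^1}.\label{product}
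\end{gather}

For $\zeta=\lambda^{1/2}e^{i\gamma}\in\bbC\setminus\{0\}$ and $\beta\in\bbC$, we define
\begin{gather*}
W_\zeta=W_{\lambda,\gamma}=\frac{\sqrt3\,\zeta}{\sqrt{r^2+3\lambda^2}},\qquad\sigma_\zeta=rW_\zeta-\sqrt3\,\zeta,\\
Z_\zeta[\beta]=\partial_\theta W_{\zeta+\theta\beta}|_{\theta=0},\qquad L_\zeta=\Delta+f'(W_\zeta).
\end{gather*}
Then $L_\zeta Z_\zeta[\beta]=0$. The space $Z_1[\bbC]$ is the real span of $iW$ and $\Lambda W=W^3-\frac12W$. For $j,k\ge0$,
\begin{equation}\label{Wbounds}
|\partial_r^kD_\zeta^jW_\zeta|\lesssim\frac{|\zeta|^{1-j}}{(r+\lambda)^{1+k}},\qquad|\partial_r^kD_\zeta^j\sigma_\zeta|\lesssim\frac{|\zeta|^{1-j}\lambda^2}{(r+\lambda)^{2+k}}.
\end{equation}

\subsection{Preliminary estimates}
In this subsection and in Section~\ref{sec:smooth}, $e^{it\partial_r^2}$ is the Dirichlet group on $\R^+$, and $\cD G(t)=-i\int_{t'<t}e^{i(t-t')\partial_r^2}G(t')\,dt'$.

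\begin{lem}[Free smoothing]\label{lem:KY}
We have $\|r^{-1}e^{it\partial_r^2}q\|_{L^2L^2}\lesssim\|q\|$. Uniformly in positive nonincreasing weights $m(t)$,
\[
\|mr^{-1}\cD G\|_{L^2L^2}+\|m\cD G\|_{L^\infty L^2}\lesssim\min\{\|mrG\|_{L^2L^2},\|mG\|_{L^1L^2}\}.
\]
The same estimates hold with $\partial_r^2-2r^{-2}$ in place of $\partial_r^2$.
\end{lem}
\begin{proof}
For $m=1$, restrict the Kato--Yajima estimates for the weight $|x|^{-1}$ on $\R^3$ \cite{KY} to spherical harmonics of degree $0$ and $1$, and use duality and Minkowski's inequality. For general $m$, use $m(t)\le m(t')$ for $t'<t$. In the $L^2_t\to L^2_t$ case, write $m^2=\int_0^\infty\mathbf 1_{\{m^2>y\}}dy$ and apply the unweighted bound on each initial interval $\{m^2>y\}$.
\end{proof}

Let $G$ be as in the lemma, and let $q\in L^\infty_{\mathrm{loc}}L^2$ solve $Pq=G$ in distributions on $r>0$. If $q/r\in L^2_{\mathrm{loc}}L^2$, then $q$ obeys the Dirichlet Duhamel formula: test with $\eta(nr)\psi$, where $\psi(t,0)=0$, and let $n\to\infty$. For $\partial_r^2-2r^{-2}$, which is essentially self-adjoint on $C_c^\infty(\R^+)$, no condition on $q/r$ is needed.

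Let $H=-L_1$, $(g,h)=\Re\int g\bar h\,r^2dr$, and $\|g\|_{\Mor}^2=\|r\jr^{-1}g_r\|^2+\|r\jr^{-2}g\|^2$. By \cite{DM}, the kernel of $H$ in $\dot H^1_{\rad}$ is $Z_1[\bbC]$, and there are $e_0>0$ and radial Schwartz functions $\cY_\pm$ with $-iH\cY_\pm=\pm e_0\cY_\pm$ and $(H\cY_+,\cY_-)=-1$. Put $\alpha_\pm(g)=-(H\cY_\mp,g)$.

\begin{prop}[{\cite[Section 4 and Proposition 4.2]{Kim}}]\label{prop:Kim}
There is a bounded projection $\Pi$ on $\dot H^1_{\rad}$, with kernel spanned by $\cY_\pm$ and $\ker H$, such that
\[
g-\Pi g-\alpha_+(g)\cY_+-\alpha_-(g)\cY_-\in\ker H\qquad\text{for all }g.
\]
For $g$ in its range, $(Hg,g)\sim\|g\|_{\dot H^1}^2$ and $(Hg,\Pi h)=(Hg,h)$. The flow $U_c(t)$ of $\partial_tg=\Pi(-iH)g$ on this range conserves $(Hg,g)$. If $F\in L^1_{\mathrm{loc}}([t_1,\infty);\Pi\dot H^1_{\rad})$ and $|(Hg,F(t))|\le\psi(t)\|g\|_{\Mor}$ for all $g\in\Pi\dot H^1_{\rad}$, then
\[
\Big\|\int_{t_1}^tU_c(t-t')F(t')\,dt'\Big\|_{L^2((t_1,\infty);\Mor)}\lesssim\|\psi\|_{L^2}.
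\]
\end{prop}

\section{Spacetime estimates around a modulated bubble}\label{sec:smooth}

Fix a nonzero function $0\le\phi\in C_c^\infty(\frac12,1)$, and put $\langle g\rangle_\lambda=\int\phi(y)g(\lambda y)\,dy$. Since $W$ and $\Lambda W$ are positive on $[0,1]$, the map $\beta\mapsto\langle Z_\zeta[\beta]\rangle_\lambda$ is invertible. Given a locally Lipschitz curve $\zeta(t)$, we study the following problem for $\eps$ and $\nu$:
\begin{equation}\label{lin}
i\partial_t\eps+L_\zeta\eps+iZ_\zeta[\nu]=F,\qquad\langle\eps\rangle_\lambda=0.
\end{equation}

\begin{prop}[Modulated smoothing]\label{prop:smooth}
There is $\delta>0$ such that the following holds, with absolute implicit constants.
\begin{enumerate}
\item Let $I=(t_-,\infty)$ with $t_-\ge-\infty$, and suppose that $s(t)=\int^t\lambda^{-2}$ maps $I$ onto $\R$. Let $m>0$ be nonincreasing and locally Lipschitz, with
\begin{equation}\label{slow}
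\lambda^2\big(|\dot\zeta/\zeta|+|\dot m/m|\big)\le\delta.
\end{equation}
If $mF\in L^2Y+L^1\dot H^1$, then \eqref{lin} has a unique solution with $m\eps\in L^2X\cap L^\infty\dot H^1$ and $\|\eps(t)\|_{\dot H^1}\to0$ as $t\to t_-$. It satisfies
\[
\|m\eps\|_{L^2X\cap L^\infty\dot H^1}\lesssim\|mF\|_{L^2Y+L^1\dot H^1}.
\]
\item Suppose that $\lambda^2|\dot\zeta/\zeta|\le\delta$ on a compact interval, and that $\eps\in C\dot H^1\cap L^2X$ solves \eqref{lin} there. Then
\[
\|\eps\|_{L^2X}\lesssim\|\eps\|_{L^\infty\dot H^1}+\|F\|_{L^2Y+L^1\dot H^1}.
\]
\end{enumerate}
\end{prop}
No bound on the total variation of $\log\zeta$ is assumed.

\subsection{Conjugation}
Let
\[
q=\cQ_\lambda\eps=rW(r/\lambda)\,\partial_r\Big(\frac{\eps}{W(r/\lambda)}\Big)=r\eps_r+\frac{r^2}{r^2+3\lambda^2}\eps.
\]
Let $\cI_\lambda$ be the inverse of $\cQ_\lambda$ on $\{\langle\eps\rangle_\lambda=0\}$, obtained by one integration. For $\eps=\cI_\lambda q$, Hardy's inequalities on $(0,\lambda)$ and $(\lambda,\infty)$ give
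\begin{equation}\label{equiv}
\begin{gathered}
\|(r+\lambda)^{-a}\eps\|\lesssim\|(r+\lambda)^{-a}q\|\quad(a=0,1,2),\\
\|\eps\|_{\dot H^1}\sim\|q\|,\qquad\|\eps\|_X\sim\|q/r\|,\qquad|\eps|\le(r+\lambda)^{1/2}\|\eps\|_X.
\end{gathered}
\end{equation}

Let $\sP_\zeta$ be the real-linear projection onto $\{\langle\cdot\rangle_\lambda=0\}$ along $iZ_\zeta[\bbC]$. We define $B_\zeta$ by $\cQ_\lambda\sP_\zeta L_\zeta\cI_\lambda=\partial_r^2-B_\zeta$. Dropping the subscripts when $\zeta=1$, we have
\[
\cQ(\Delta+W^4)=(\partial_r^2-\mathcal U)\cQ,\qquad\mathcal U=\frac{9(2+r^2)}{r^2(3+r^2)^2}=\frac2{r^2}-\frac{3+2r^2}{(3+r^2)^2}.
\]
Hence
\begin{equation}\label{Bformula}
Bq=\mathcal Uq-4\cQ(W^4\Re\eps)+\cQ(1-\sP)L\eps.
\end{equation}
Since $\cQ W=0$ and $\cQ\Lambda W=O(\jr^{-3})$, the last term is $O(\jr^{-3}\|\eps\|_{L^2(0,1)})$. The middle term is $O(\jr^{-4}(|q|+|\eps|))$. With $B^\flat=B-2r^{-2}$, we obtain from \eqref{equiv}
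\begin{equation}\label{Bbounds}
\|r\jr Bq\|\lesssim\|r^{-1}\jr^{-1}q\|,\qquad\|\jr B^\flat q\|\lesssim\|\jr^{-1}q\|.
\end{equation}

Applying $\cQ_\lambda\sP_\zeta$, we see that \eqref{lin} is equivalent to
\begin{equation}\label{qeq}
Pq=B_\zeta q+B'q+\cQ_\lambda\sP_\zeta F,\qquad B'q=-\dot\lambda\,\cQ_\lambda\sP_\zeta\big(i(\partial_\lambda\cI_\lambda)q\big).
\end{equation}
Differentiating $\cQ_\lambda\cI_\lambda=1$ and $\langle\cI_\lambda q\rangle_\lambda=0$ in $\lambda$ shows that, at $\lambda=1$, $|B'q|\lesssim|\dot\lambda|(\jr^{-2}|\eps|+\jr^{-3}\|\eps\|_{L^2(0,1)})$. By scaling, \eqref{hardy} and \eqref{equiv},
\begin{equation}\label{Bprime}
\|rB'q\|\lesssim\delta\|q/r\|,\qquad\|r\cQ_\lambda\sP_\zeta F\|\lesssim\|F\|_Y,\qquad\|\cQ_\lambda\sP_\zeta F\|\lesssim\|F\|_{\dot H^1}.
\end{equation}
The multiplier $\nu$ is recovered by applying $\langle\cdot\rangle_\lambda$ to \eqref{lin}. If $F=F_1+F_2$, this gives
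\begin{equation}\label{nu}
|\nu|\lesssim\lambda^{-1/2}(\|\eps\|_X+\|F_1\|_Y)+\lambda^{1/2}\|F_2\|_{\dot H^1}.
\end{equation}

\subsection{Frozen parameters}

\begin{lem}\label{lem:frozen}
For $rG\in L^2(\R\times\R^+)$, the equation $q=\cD(Bq+G)$ has a unique solution with $q/r\in L^2(\R\times\R^+)$. Moreover, $\|q/r\|_{L^2L^2}\lesssim\|rG\|_{L^2L^2}$.
\end{lem}
\begin{proof}
For existence, we may assume by density that $G$ has compact support in time. Let $q_1$ be the retarded solution of $(P-2r^{-2})q_1=G$, and put $G_2=B^\flat q_1$. By Lemma~\ref{lem:KY} and \eqref{Bbounds}, $q_1/r$ and $\jr G_2$ are controlled in $L^2L^2$. It remains to solve $Pq_2=Bq_2+G_2$. With $F=-i\cI G_2$, this means solving $\partial_t\eps=-iH\eps+F$ modulo $\ker H$. We have
\[
|(Hg,F)|=\Big|\Re\int\cQ g\,\overline{\cQ F}\,dr-4\int W^4\Re g\,\Re F\,r^2dr\Big|\lesssim\|g\|_{\Mor}\|\jr G_2\|.
\]
Let $a_\pm$ be the $L^2(\R)$ solutions of $\dot a_\pm=\pm e_0a_\pm+\alpha_\pm(F)$. We take
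\[
\eps=\int_{-\infty}^tU_c(t-t')\Pi F(t')\,dt'+a_+\cY_++a_-\cY_-+Z_1[\beta(t)],
\]
with $\beta$ chosen so that $\langle\eps\rangle_1=0$. By Proposition~\ref{prop:Kim}, $\eps$ is controlled in $L^2\Mor$. Thus $q_2=\cQ\eps$ has $\jr^{-1}q_2$ controlled in $L^2L^2$. Also $q_2\in CL^2$ tends to $0$ as $t\to-\infty$, and $(P-2r^{-2})q_2=B^\flat q_2+G_2$. Lemma~\ref{lem:KY} and \eqref{Bbounds} now control $q_2/r$, and $q=q_1+q_2$ is the required solution.

For uniqueness, let $q=\cD Bq$. Then $\eps=\cI q$ is bounded in $\dot H^1$, tends to $0$ as $t\to-\infty$, and solves $\partial_t\eps=-iH\eps$ modulo $\ker H$. The functions $\alpha_\pm(\eps)$ are bounded multiples of $e^{\pm e_0t}$, so they vanish. The conserved quantity $(H\Pi\eps,\Pi\eps)$ vanishes too. Hence $\eps\in\ker H$, and $\langle\eps\rangle_1=0$ gives $\eps=0$.
\end{proof}

\subsection{Patching in time}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
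Let $\omega=\lambda/(r+\lambda)$. On $L^2(I\times\R^+)$, define
\[
\sK=\omega r^{-1}\cD r^{-1}\omega,\qquad\sB=\omega^{-1}rB_\zeta r\omega^{-1}.
\]
Both are bounded, by Lemma~\ref{lem:KY} and \eqref{Bbounds}. The coefficients in \eqref{Bformula} and in $\cI_\lambda$ keep their bounds when differentiated in $\log\lambda$ or $\gamma$. Hence the operator $\sB(t)$ on $L^2(\R^+)$ depends on $\log\zeta(t)$ in a Lipschitz way. We claim that $1-m\sK m^{-1}\sB$ has a bounded inverse. We choose a large constant $S$, and then $\delta\ll1/S$.

\textbf{Step 1.} The Dirichlet kernel is $O(rr'|t-t'|^{-3/2})$, and $\|\omega\|^2=\lambda$. So the operator-valued kernel of $\sK$ satisfies
\[
\|\sK(t,t')\|\lesssim(\lambda\lambda')^{1/2}|t-t'|^{-3/2},
\]
where primes denote values at $t'$. If $|s-s'|\le S$, then $\lambda'\sim\lambda$ and $|t-t'|\sim\lambda^2|s-s'|$ by \eqref{slow}. If $|s-s'|>S$, then $|t-t'|\gtrsim S\max(\lambda,\lambda')^2$. Therefore
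\begin{equation}\label{schur}
\int\min\Big(1,\frac{|s-s'|}S\Big)\|\sK(t,t')\|\,dt'\lesssim\frac1S\int_0^S\frac{dy}{y^{1/2}}+\frac{\lambda^{1/2}}{S^{1/4}}\int_{S\lambda^2}^\infty\frac{dy}{y^{5/4}}\lesssim S^{-1/2}.
\end{equation}
The same holds for the integral in $t$. By Schur's test, multiplying the kernel by any function that is $O(\min(1,|s-s'|/S))$ gives an operator of norm $O(S^{-1/2})$.

This applies to $m\sK m^{-1}-\sK$, because $m$ is nonincreasing and $\sK$ is retarded. It also applies to the part of $\sK$ with $|s-s'|>S$. Let $\sK^0$ be the remaining part of $\sK$. It suffices to invert $A=1-\sK^0\sB$.

\textbf{Step 2.} Choose $\theta\in C_c^\infty(-1,1)$ with $\sum_j\theta(\cdot-j)^2=1$, and put $\theta_j(t)=\theta(s(t)/S-j)$. Let $A_j$ be the operator $A$ on $L^2(\R\times\R^+)$ for the constant curve equal to $\zeta|_{s=jS}$.

For a constant curve, Lemma~\ref{lem:frozen} and scaling show that $1-\sK\sB$ is invertible. Indeed, the unique solution of $y-\sK\sB y=h$ is $y=h+\omega q/r$, where $q=\cD(B_\zeta q+r^{-1}\omega\sB h)$. By Step 1, the inverses $A_j^{-1}$ exist and are uniformly bounded.

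The operators $\theta_jA-A_j\theta_j$ and $A\theta_j-\theta_jA_j$ involve only times with $|s-jS|\le3S$. Their norms are $O(S^{-1/2}+\delta S)$, because commuting with $\theta_j$ costs $O(S^{-1/2})$ by \eqref{schur}, and freezing $\omega$ and $\sB$ costs $O(\delta S)$. Changing the truncation of the kernel costs $O(S^{-1/2})$ as well. For $\mathsf R=\sum_j\theta_jA_j^{-1}\theta_j$, we have
\[
\mathsf RA-1=\sum_j\theta_jA_j^{-1}(\theta_jA-A_j\theta_j),\qquad A\mathsf R-1=\sum_j(A\theta_j-\theta_jA_j)A_j^{-1}\theta_j.
\]
By bounded overlap, $\mathsf R$ is bounded and both sums have small norm. This proves the claim.

\textbf{Step 3.} With $y=m\omega q/r$, the equation $q=q_0+\cD B_\zeta q$ becomes $(1-m\sK m^{-1}\sB)y=m\omega q_0/r$. By the claim and Lemma~\ref{lem:KY}, it has a unique solution, and
\[
\|mq/r\|_{L^2L^2}\lesssim\|mq_0/r\|_{L^2L^2}.
\]
By \eqref{Bprime} and a Neumann series, the same is true with $B_\zeta+B'$ in place of $B_\zeta$. Taking $q_0=\cD\cQ_\lambda\sP_\zeta F$ proves (1); the $L^\infty\dot H^1$ bound follows from Lemma~\ref{lem:KY}.

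For (2), let the interval be $[t_1,t_2]$. Extend $\zeta$ by constants, extend $q$ and $F$ by zero, and take $m=1$. Then $q=q_0+\cD(B_\zeta+B')q$, where
\[
q_0=\cD\cQ_\lambda\sP_\zeta F+\mathbf 1_{t\ge t_1}e^{i(t-t_1)\partial_r^2}q(t_1)-\mathbf 1_{t>t_2}e^{i(t-t_2)\partial_r^2}q(t_2).
\]
Lemma~\ref{lem:KY} bounds $q_0/r$, and (2) follows.
\end{proof}

\section{The outer solution}\label{sec:outer}

In Sections~\ref{sec:outer}--\ref{sec:exact}, $\mu$ is a flat rate satisfying \eqref{logint}, and $\varrho=r+\mu(t)$. We write $g=\cO(A)$ if, on some interval $0<t\le t_0$,
\[
|\partial_t^jg|\le C_{j,\kappa}\,\mu^{-\kappa}A\qquad\text{for all }j\ge0,\ \kappa>0.
\]
We use the same notation for bounds in a spatial norm. We write $g=\cO_1(A)$ if both $g$ and $\varrho g_r$ are $\cO(A)$.

Extend $\mu$ by zero to $t<0$. The Landau--Kolmogorov inequality on $(-\infty,t]$ gives $|\mu^{(j)}(t)|\le C_n\mu(t)^{1-j/n}$ for all $n>j$. Hence $\mu^a=\cO(\mu^a)$ for all real $a$. By flatness, $t^{-1}=\cO(1)$.

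\begin{prop}[Outer solution]\label{prop:outer}
There are $t_0>0$ and $V_0,w_*\in C^\infty([0,t_0];H^\infty(\R))$ with the following properties.
\begin{enumerate}
\item $V_0$ is even in $r$, $V_0=\cO(\mu^{1/2})$ in every $H^k$, and $|V_0(t,0)|^2=(3+o(1))\mu(t)$. Moreover, $PV_0=\cO(\mu^N)$ in $H^k(|r|<15)$ for all $k,N$.
\item $w_*=0$ for $r\le2$, and $\sup_t\|w_*\|_{H^2}$ can be taken arbitrarily small.
\item $V=V_0+w_*$ satisfies $PV+r^{-4}f(V)=\cO(\mu^{3/2})$ in $H^1(r>1)$.
\end{enumerate}
\end{prop}

\subsection{Gaussian beams}
We first construct $V_0$. Put $\ell=\sum_{n\ge1}\kappa_n\mu^{1/n}$, where the $\kappa_n>0$ are so small that $\ell\le t$ and $\ell\mu'/\mu\le1$. Then $0\le\ell'\le1$, and both $\ell$ and $1/\ell$ are $\cO(1)$. Let $k=\ell^{-4}$, and let $\Gamma$ be a primitive of $k^2$. With $\ell$ and $k$ evaluated at $t'$, the beam
\[
G_{t'}(\tau,r)=\frac{2k}{\sqrt{\pi(\ell^2+4i\tau)}}\exp\Big(ikr-ik^2\tau-\frac{(r-2k\tau)^2}{\ell^2+4i\tau}\Big)
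\]
solves the free equation in $(\tau,r)$. For small $t$, we set
\begin{gather*}
g(t,r)=\int_0^{1/10}\mu(t')^{1/2}e^{-i\Gamma(t')}\chi\big(k(t')(t-t')/10\big)\,G_{t'}(t-t',r)\,dt',\\
V_0(t,r)=\tfrac{\sqrt3}2\big(g(t,r)+g(t,-r)\big).
\end{gather*}

On the support of the integrand, $\tau=t-t'$ satisfies $|\tau|\le20\ell(t')^4$. There the ratios $\ell(t')/\ell(t)$ and $\mu(t')/\mu(t)$ are $1+O(\ell^3)$, and the Gaussian factor is at most $e^{-c(r-2k\tau)^2/\ell^2}$. Each derivative costs a power of $1/\ell$, so $V_0=\cO(\mu^{1/2})$ in every Sobolev norm.

To find the trace, write $\tau=\ell(t)^5x$. Since $|\Gamma''|\lesssim\ell^{-9}$, we have $\Gamma(t')+k(t')^2\tau=\Gamma(t)+O(\ell x^2)$. Dominated convergence gives
\[
\mu(t)^{-1/2}e^{i\Gamma(t)}g(t,0)\to\frac2{\sqrt\pi}\int e^{-4x^2}dx=1\qquad\text{as }t\to0.
\]

In $Pg$, the time derivative falls on $\chi$, so $|2k\tau|\ge20$. For $|r|\le15$, the Gaussian factor is then at most $e^{-c/\ell^2}\le e^{-c/t^2}$. This is $O(\mu^N)$ for every $N$, because \eqref{logint} and monotonicity give $t\log\mu(t)\to0$. This proves part (1) of Proposition~\ref{prop:outer}.

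\subsection{A right inverse that almost preserves supports}

\begin{lem}\label{lem:T}
Let $0<t_0\le1$ and $1/c\le a\le1$. On $[0,t_0]\times\R$ there is an operator $\cT$ with $P\cT=1$ and $\|\cT F\|_{L^\infty H^k}\le\|F\|_{L^1H^k}$ for all $k$, with the following property. If $F$ is supported in $\{r\ge\rho-ct\}$, then
\[
\|\cT F(t)\|_{H^{k+1}(r<\rho-a-\frac43ct)}\lesssim_kc^3e^{-ac/48}\|F\|_{L^1H^k}.
\]
\end{lem}
\begin{proof}
Let $\xi_0=-7c/12$, $d^2=c/(6a)$, and $\mathfrak m(\xi)=\pi^{-1/2}\int_{-\infty}^{(\xi-\xi_0)/d}e^{-x^2}dx$. Using the free group on $\R$, we set
\[
\cT F(t)=-i\int_0^te^{i(t-t')\partial_r^2}\mathfrak m(D)F(t')\,dt'+i\int_t^{t_0}e^{i(t-t')\partial_r^2}(1-\mathfrak m(D))F(t')\,dt'.
\]
Only the last assertion needs proof. Let $K_+(t,r)$, for $t\ge0$, and $K_-(t,r)$, for $t\le0$, be the two convolution kernels. Put
\[
y=2\xi_0t-r,\qquad y_0=a+c|t|/6.
\]
In view of the supports, we need $K_+$ only for $r\le-a-\frac43ct$, and $K_-$ only for $r\le-a-ct$. In both cases $y\ge y_0$.

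Let $b_0=ac/(24y_0)$. In $2\pi K_+=\int\mathfrak m(\xi)e^{i\xi r-i\xi^2t}d\xi$, we move the contour to
\[
\xi=\xi_0+x-ib,\qquad b=b_0+\tfrac12\max(x,0),\qquad x\in\R.
\]
This is allowed because $y>0$ and $t\ge0$. On the new contour, $|e^{i\xi r-i\xi^2t}|=e^{-b(y+2tx)}$. For $x\le0$, we have $|\mathfrak m|\le e^{(b^2-x^2)/d^2}$. For $x\ge0$, we have $|1-\mathfrak m|\le e^{(b^2-x^2)/d^2}\le e^{2b_0^2/d^2}$. Using $2b_0t|x|\le x^2/(2d^2)+2b_0^2t^2d^2$, we bound the integrand by
\[
2e^{-b_0y+2b_0^2(d^{-2}+t^2d^2)}\big(e^{-x^2/(2d^2)}+e^{-a|x|/2}\big).
\]
Since $d^{-2}+t^2d^2\le6y_0^2/(ac)$, the first exponent is at most $-ac/48-b_0(y-y_0)$. The numbers $d$, $1/a$, $b_0$ and $1/b_0$ are all $O(c)$. Therefore
\[
\int_{y\ge y_0}(|K_+|+|\partial_rK_+|)\,dr\lesssim c^3e^{-ac/48}.
\]
The same computation with $(x,t)$ replaced by $(-x,-t)$ treats $K_-$. Young's inequality finishes the proof.
\end{proof}

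\subsection{The Newton scheme}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Let $F_0=-\eta(r-9)PV_0$, which is supported in $r\ge10$. Let $\cN(w)$ be $\eta(r)r^{-4}$ times the sum of the terms of $f(V_0+w)$ of degree at least three in $(w,\bar w)$. We will find a small $w\in C^\infty([0,t_0];H^\infty(\R))$ with
\begin{equation}\label{weq}
Pw+\cN(w)=F_0,\qquad w=\cO(\mu^{3/2})\ \text{ in every }H^k(r<5).
\end{equation}
Then $w_*=\eta(r-1)w$ satisfies (2). It satisfies (3) because each omitted term of $f(V_0+w)$ contains at least three factors $V_0$ or $\overline{V_0}$.

\textbf{Step 1.} We choose the parameters. Let
\[
c_j=(4/3)^j,\qquad b_j=3c_j^{-1}|\log\mu(1/c_{j+1})|,\qquad\Psi_j=c_j\sum_{i\ge0}(8/9)^{|i-j|}b_i.
\]
By \eqref{logint} and monotonicity, $\sum b_j<\infty$. Consequently,
\begin{equation}\label{Psi}
\frac{32}{27}\le\frac{\Psi_{j+1}}{\Psi_j}\le\frac32,\qquad e^{-\Psi_j}\le\mu(1/c_{j+1})^3,\qquad\sum_j\frac{\Psi_j}{c_j}<\infty.
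\end{equation}
Put $a_j=48\Psi_j/c_j$, $\rho_j=9+2\sum_{i\ge j}a_i$, and $\Sigma_j=\{r\ge\rho_j-c_jt\}$. We only use $j\ge j_0$, where $j_0$ is large. Then $\rho_j\le10$ and $1/c_j\le a_j\le1$. Let $\cT_j$ be the operator of Lemma~\ref{lem:T} for $(a_j,c_j)$, and let
\[
\chi_j=\eta\big(1+(r-\rho_{j+1}+c_{j+1}t)/a_j\big).
\]
This cutoff equals $1$ on $\Sigma_j$ and is supported in $\Sigma_{j+1}$. Its derivatives are supported in $\{r\le\rho_j-a_j-\frac43c_jt\}$.

\textbf{Step 2.} Write $\|\cdot\|_k$ for the norm of $C([0,t_0];H^k(\R))$. We construct $w_j$ such that $w_j$ and $E_j=Pw_j+\cN(w_j)-F_0$ are supported in $\Sigma_j$, and $\|E_j\|_2\le e^{-\Psi_j}$. We start from $w_{j_0}=0$, choosing $t_0$ so small that $\|F_0\|_2\le e^{-\Psi_{j_0}}$.

As long as $\|w_j\|_2$ is small, the equation
\[
h_j=-\cT_j\big(E_j+\cN'(w_j)h_j\big)
\]
has a solution with $\|h_j\|_2\le2\|E_j\|_2$. The argument of $\cT_j$ is supported in $\Sigma_j$, because $\cN'(0)=0$. We set $w_{j+1}=w_j+\chi_jh_j$. Since $\chi_j=1$ on $\Sigma_j$,
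\begin{equation}\label{Enext}
E_{j+1}=[P,\chi_j]h_j+\cN(w_{j+1})-\cN(w_j)-\cN'(w_j)\chi_jh_j.
\end{equation}
This is supported in $\Sigma_{j+1}$. By Lemma~\ref{lem:T} and \eqref{Psi},
\[
\|E_{j+1}\|_2\le c_j^C\big(e^{-\Psi_j}\|E_j\|_2+\|E_j\|_2^2\big)\le e^{-\Psi_{j+1}}.
\]
Also $\|w_{j+1}\|_2\le\sum_{i\ge j_0}c_i^Ce^{-\Psi_i}$, which is as small as we wish. The induction therefore continues.

\textbf{Step 3.} By Leibniz's rule and interpolation,
\[
\|\cN'(w_j)h\|_k\le\tfrac12\|h\|_k+C_k(1+\|w_j\|_k)\|h\|_2.
\]
With $A_{j,k}=1+\|w_j\|_k+\|E_j\|_k$, this gives $\|h_j\|_k\le C_kA_{j,k}$. Lemma~\ref{lem:T} recovers the derivative lost in $[P,\chi_j]$. So \eqref{Enext} yields $A_{j+1,k}\le c_j^{C_k}A_{j,k}$, and hence $A_{j,k}\lesssim_ke^{C_kj^2}$. Interpolating with the bound in $\|\cdot\|_2$, we get
\[
\|\chi_jh_j\|_k\lesssim_ke^{-\Psi_j/2}\qquad\text{for every }k.
\]
Thus $w=\sum_j\chi_jh_j$ converges in every $\|\cdot\|_k$ and solves the equation in \eqref{weq}.

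At time $t$, the $j$-th term vanishes on $r<5$ unless $c_{j+1}t>1$. By \eqref{Psi}, the remaining terms sum to $O(\mu(t)^{3/2})$ in every $H^k$. The equation gives smoothness in time and the corresponding bounds for the time derivatives.
\end{proof}

\section{Modified profiles}\label{sec:profile}

For a radial function $U$, we write $e(U)=r(i\partial_tU+\Delta U+f(U))=P(rU)+rf(U)$.

\begin{prop}[Modified profile]\label{prop:profile}
There are $\zeta(t)$ and $U(t,r)$, defined for small $t>0$, such that $\zeta=\cO(\mu^{1/2})$, $|\zeta|^2=(1+o(1))\mu$,
\begin{equation}\label{Ubounds}
U-W_\zeta=\cO_1(\mu^{1/2}\varrho)\ \text{ on }r\le2,\qquad rU-w_*=\cO(\mu^{1/2})\ \text{ in }H^1(r>1),
\end{equation}
and $e(U)=\cO(\mu^N)$ in $H^1(\R^+)$ for every $N$.
\end{prop}
\begin{proof}
For $n=\frac32,\frac52,\dots$, we construct $(\zeta_n,U_n)$ with all these properties except the last. In its place, $e_n=e(U_n)$ will satisfy
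\begin{equation}\label{en}
e_n=\cO_1(\mu^{n+1}\varrho^{-2})\ \text{ on }r\le2,\qquad e_n=\cO(\mu^n)\ \text{ in }H^1(r>1).
\end{equation}
We will use repeatedly that, by \eqref{Wbounds} and \eqref{Ubounds},
\begin{equation}\label{potential}
f'(U_n)=\cO_1(\mu^2\varrho^{-4}),\qquad f'(U_n)-f'(W_{\zeta_n})=\cO_1(\mu^2\varrho^{-2})\qquad\text{on }r\le2.
\end{equation}

\textbf{Step 1.} For $n=\frac32$, we take $\zeta_n=V_0(t,0)/\sqrt3$ and $rU_n=\sigma_{\zeta_n}+V$. Since $V_0$ is even, $U_n-W_{\zeta_n}=(V_0-V_0(t,0))/r=\cO_1(\mu^{1/2}\varrho)$ on $r\le2$. Moreover,
\[
e_n=i\partial_t\sigma_{\zeta_n}+PV+r\big(f(U_n)-f(W_{\zeta_n})\big).
\]
Hence \eqref{en} follows from \eqref{Wbounds}, \eqref{potential} and Proposition~\ref{prop:outer}.

\textbf{Step 2.} Given $U_n$, we first make an inner correction. On $[0,2]$, we solve
\[
h_{rr}+f'(W_{\zeta_n})h=-e_n,\qquad h(t,0)=h_r(t,0)=0.
\]
We have $\int_0^r\mu^{n+1}\varrho^{-2}dr=\mu^nr/\varrho$ and $\int r|W_{\zeta_n}|^4dr\lesssim1$. Gronwall's inequality, applied to $h$ and then to its time derivatives, gives $h_r=\cO(\mu^nr/\varrho)$. Hence $h/r=\cO_1(\mu^n)$. Since $\mu^n\le\mu^{1/2}\varrho$, the function $U'=U_n+\chi h/r$ still satisfies \eqref{Ubounds}. Its error is
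\[
e'=\eta e_n+i\chi h_t+[\partial_r^2,\chi]h+r\big(f(U')-f(U_n)\big)-\chi f'(W_{\zeta_n})h.
\]
By \eqref{potential}, $e'=\cO(\mu^n)$ in $L^2\cap L^\infty(\R^+)$.

\textbf{Step 3.} We next make an outer correction. On $\R^+$, we solve
\[
Pv+\eta f'(U')v=-e',\qquad v_r(t,0)=0,\qquad v(0,r)=0.
\]
The potential is smooth up to $t=0$ with values in $L^\infty$, and the source is flat at $t=0$. Apply the $L^2$ energy estimate to each $\partial_t^jv$. Since $\mu$ is nondecreasing, we get $v=\cO(\mu^n)$ in $L^2$. The equation then gives $v=\cO(\mu^n)$ in $H^2$, and afterwards $v_{rr}=\cO(\mu^n)$ in $L^\infty$. By the Neumann condition, $(v-v(t,0))/r=\cO_1(\mu^n\varrho)$. We define
\[
\zeta_{n+1}=\zeta_n+v(t,0)/\sqrt3,\qquad U_{n+1}=U'+W_{\zeta_{n+1}}-W_{\zeta_n}+(v-v(t,0))/r.
\]
Then $r(U_{n+1}-U')=\sigma_{\zeta_{n+1}}-\sigma_{\zeta_n}+v$, and \eqref{Ubounds} persists. The new error is
\begin{align*}
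e_{n+1}={}&i\partial_t(\sigma_{\zeta_{n+1}}-\sigma_{\zeta_n})-\eta f'(U')v\\
&+r\big(f(U_{n+1})-f(W_{\zeta_{n+1}})\big)-r\big(f(U')-f(W_{\zeta_n})\big).
\end{align*}

On $r\le2$, the first line is $\cO_1(\mu^{n+2}\varrho^{-2})$. In the second line, the bubble changes by $\cO_1(\mu^n/\varrho)$ and the remainder by $\cO_1(\mu^n\varrho)$. By \eqref{potential}, this line obeys the same bound. On $r>1$, the term linear in $v$ cancels, up to $\chi f'(U')v=\cO(\mu^{n+2})$. So $e_{n+1}=\cO(\mu^{n+2}+\mu^{2n})$ in $H^1(r>1)$. This proves \eqref{en} for $n+1$.

\textbf{Step 4.} We sum the corrections by Borel's method. The increment $D_n=U_{n+1}-U_n$ is $\cO_1(\mu^n/\varrho)$ on $r\le2$, and $rD_n=\cO(\mu^n)$ in $H^1(r>1)$. Also,
\[
P(rD_n)=e_{n+1}-e_n-r\big(f(U_{n+1})-f(U_n)\big)=\cO(\mu^{n-3})\quad\text{in }H^1(\R^+).
\]
Since $t^{-1}=\cO(1)$, these three bounds hold for $\chi(t/t_n)D_n$, uniformly in small $t_n$. We choose $t_n\to0$ so fast that, after giving up one power of $\mu$, they hold with constant $2^{-n}$ for all time derivatives of order at most $n$. We set
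\[
\zeta=\zeta_{5/2},\qquad U=U_{5/2}+\sum_{n\ge5/2}\chi(t/t_n)D_n.
\]
Since $\mu^{5/2}/\varrho\le\mu^{1/2}\varrho$, the bounds \eqref{Ubounds} hold. Comparing $U$ with $U_n$ near $t=0$ gives $e(U)=\cO(\mu^{n-4})$ in $H^1(\R^+)$ for every $n$.
\end{proof}

\section{Construction of the blow-up solutions}\label{sec:exact}

Fix a small $t_1>0$. We replace $\zeta(t)$ and $\mu(t)$ by their values at $\int_0^t\chi(t'/t_1)\,dt'$. They are then defined on $(0,\infty)$, unchanged for $t\le t_1$, and constant for $t\ge2t_1$. Let $\vartheta(t)=\chi(2t/t_1)$, and for $N\ge4$ let
\[
m_N(t)=\mu(t)^{-4}\mu(\min(t,\tau_N))^{4-N}.
\]
We have $\lambda^2(|\dot\zeta/\zeta|+|\dot\mu/\mu|)\lesssim\mu$. So \eqref{slow} holds for every $m_N$, if $t_1$ and then the $\tau_N$ are small.

Every $g(t)\in\dot H^1_{\rad}$ splits uniquely as $g=\eps+Z_\zeta[\beta]$ with $\langle\eps\rangle_\lambda=0$. We put
\[
\|g\|_{\cX_N}=\|m_N\eps\|_{L^2X\cap L^\infty\dot H^1}+\|m_N\beta\|_{L^\infty(0,3t_1)},\qquad\|F\|_{\cF_N}=\|m_NF\|_{L^2Y+L^1\dot H^1}.
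\]
The values of $\beta$ for $t>3t_1$ are determined by the equations below and play no role. Let
\[
\mathcal V=f'(U)-f'(W_\zeta),\qquad\cL=i\partial_t+L_\zeta+\vartheta\mathcal V.
\]

\begin{lem}[Linear estimate]\label{lem:linear}
For $F\in\cF_N$, the equation $\cL g=F$ on $(0,\infty)$ has a unique solution in $\cX_N$. It satisfies $\|g\|_{\cX_N}\le C\|F\|_{\cF_N}$, with $C$ independent of $N$ and $t_1$.
\end{lem}
\begin{proof}
The equation is \eqref{lin} with $\nu=\dot\beta$ and with source
\begin{equation}\label{source}
F-i(\partial_tZ_\zeta)[\beta]-\vartheta\mathcal Vg.
\end{equation}
We first omit the last two terms. Proposition~\ref{prop:smooth} gives $\eps$. By \eqref{nu}, we can set $\beta=\int_0^t\nu$.

To bound $\beta$ without losing powers of $\lambda$, we test at distance one from the origin. Choose $\psi\in C_c^\infty(1,2)$ with integral $1$, and let $\Xi=\int\psi\,rg\,dr$. By \eqref{Wbounds} and \eqref{lin},
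\[
|\Xi-\sqrt3\beta|\lesssim\|\eps\|_{\dot H^1}+\lambda^2|\beta|,\qquad|\dot\Xi|\lesssim\|F\|_{L^2(1,2)}+\|\eps\|_{\dot H^1}+|\beta|.
\]
Since $\Xi(0^+)=0$ and $m_N$ is nonincreasing, Gronwall's inequality gives the required bound on $m_N\beta$.

It remains to show that the omitted terms are small. We have $r\partial_tZ_\zeta=\partial_tD_\zeta\sigma_\zeta$, and $\mathcal V=\cO_1(\mu^2\varrho^{-2})$ on $r\le2$. From \eqref{hardy}, \eqref{Wbounds} and \eqref{equiv},
\begin{gather*}
\|(\partial_tZ_\zeta)[\beta]\|_Y+\|\vartheta\chi\mathcal Vg\|_Y\lesssim\mu^{1/4}(|\beta|+\|\eps\|_X),\\
\|\vartheta\eta\mathcal Vg\|_{\dot H^1}\lesssim|\beta|+\|\eps\|_{\dot H^1}.
\end{gather*}
These terms vanish for $t>2t_1$. So the last two terms of \eqref{source} define an operator $\cX_N\to\cF_N$ whose norm tends to $0$ with $t_1$, uniformly in $N$. A Neumann series concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
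\textbf{Step 1.} Let $E=e(U)/r$ and $\mathcal R(g)=f(U+g)-f(U)-f'(U)g$. We solve
\begin{equation}\label{geq}
\cL g=-\vartheta E-\vartheta\mathcal R(g).
\end{equation}
We have $\|\chi E\|_Y+\|\eta E\|_{\dot H^1}\lesssim\|e(U)\|_{H^1}$. Hence $\vartheta E$ and its time derivatives lie in every $\cF_N$, and $\|\vartheta E\|_{\cF_4}\to0$ as $t_1\to0$. For $t\le t_1$,
\begin{gather*}
\|U\|_{\dot H^1}\lesssim1,\qquad\|U\|_X\lesssim\mu^{-1},\\
\|g\|_{\dot H^1}\lesssim\|\eps\|_{\dot H^1}+\mu^{-1/2}|\beta|,\qquad\|g\|_X\lesssim\|\eps\|_X+\mu^{-3/2}|\beta|.
\end{gather*}
Let each of $g_3,g_4,g_5$ be either $U$ or an element of the unit ball of $\cX_4$. By \eqref{product},
\begin{equation}\label{nonlin}
\|\vartheta g_1\cdots g_5\|_{\cF_N}\lesssim\mu(t_1)^2\|g_1\|_{\cX_4}\|g_2\|_{\cX_N},
\end{equation}
uniformly in $N$, and any factor may be conjugated. Thus the Picard iteration for \eqref{geq} contracts in the unit ball of $\cX_4$ and stays bounded in each $\cX_N$. We obtain a solution $g\in\bigcap_N\cX_N$. The function $u=U+g$ solves \eqref{NLS} for $0<t\le t_1/2$.

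\textbf{Step 2.} We show that $\partial_t^kg\in\bigcap_N\cX_N$ for all $k$. Extend $g$ by zero to $t\le0$. For $0<h<t_1$, let $g^h=g(\cdot-h)$ and $d_h=(g-g^h)/h$. Since $\mu$ is nondecreasing and $\zeta$ is constant after $2t_1$, we have $d_h\in\cX_N$. Taking the difference quotient of \eqref{geq} gives
\[
\cL d_h+\mathcal R_hd_h=F_h.
\]
Here $\mathcal R_hd_h$ is a sum of products as in \eqref{nonlin}, with $g_1\in\{g,g^h\}$ and $g_2=d_h$. The function $g^h$ obeys the same weighted $\dot H^1$ and $X$ bounds as $g$, so $\mathcal R_h:\cX_N\to\cF_N$ has small norm.

The term $F_h$ consists of the difference quotient of $\vartheta E$, and of products containing a factor $g^h$ in which the difference quotient falls on $\vartheta$, $U$ or $W_\zeta$. These products vanish for $t>3t_1$. Their coefficients lose only a fixed power of $\mu(t-h)$, which $g^h$ absorbs. So $F_h$ is bounded in each $\cF_N$, uniformly in $h$.

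By Lemma~\ref{lem:linear}, $d_h$ is bounded in each $\cX_N$, and hence $\partial_tg\in\bigcap_N\cX_N$. The same argument applies inductively to the differentiated equations.

\textbf{Step 3.} By Step 2 and \eqref{hardy}, each $\partial_t^ku$ is continuous in $t>0$ with values in $\dot H^1\cap L^\infty$. Using $\Delta\partial_t^ku=-i\partial_t^{k+1}u-\partial_t^kf(u)$ and induction on $n$, we find $\nabla\partial_t^ku\in H^n(\R^3)$ for all $k$ and $n$. Next, Duhamel's formula gives
\[
g(t)=i\int_0^te^{i(t-t')\Delta}\big(E+f(U+g)-f(U)\big)(t')\,dt'.
\]
By \eqref{hardy} and \eqref{product}, the source lies in $L^2_tL^2(\R^3)$. So $g(t)\in L^2(\R^3)$, and $g(t)\to0$ in $H^1(\R^3)$ as $t\to0$. In particular, $u(t)\in H^\infty_{\rad}$.

Let $u^*=w_*(0,r)/r$. It belongs to $H^\infty_{\rad}$ and vanishes for $r\le2$. By \eqref{Ubounds}, $u\to u^*$ in $L^2$ and $u-W_\zeta\to u^*$ in $\dot H^1$ as $t\to0$. Here $\lambda=|\zeta|^2=(1+o(1))\mu$, so $u$ has no $\dot H^1$ limit at $t=0$. Since $w_*$ is arbitrarily small, we may assume that $\|u-W_\zeta\|_{\dot H^1(\R^3)}<\delta^*/2$ on some interval $(0,T]$. The solution $\overline{u(T-t)}$ has all the stated properties.
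\end{proof}

\section{Lower bound on the scale}\label{sec:lower}

Let $u$ be as in Theorem~\ref{thm:B}, with time reversed so that the blow-up occurs as $t\downarrow0$. Put $v=ru$. Implicit constants may now depend on $u$ and $r_0$, except for those multiplying $\delta_0$.

\subsection{Decomposition}
For $0<t\le t_0$, the implicit function theorem changes $\log\lambda$ and $\gamma$ by $O(\delta_0)$ so that $\eps=u-W_\zeta$ satisfies $\langle\eps\rangle_\lambda=0$. This does not affect the conclusion of the theorem. The new curve $\zeta$ is $C^1$. Differentiating the orthogonality condition gives $\lambda^2|\dot\zeta/\zeta|\lesssim\delta_0$. By \eqref{tube},
\begin{equation}\label{epspoint}
|\eps|\lesssim\delta_0r^{-1/2}\qquad\text{for }r\le r_0.
\end{equation}

\begin{lem}\label{lem:X}
We have $\int_0^{t_0}\|\eps(t)\|_X^2\,dt<\infty$.
\end{lem}
\begin{proof}
The function $\eps$ solves \eqref{lin} with $\nu=\dot\zeta$ and $F=f(W_\zeta)+f'(W_\zeta)\eps-f(W_\zeta+\eps)$. On compact subintervals of $(0,t_0]$, it lies in $L^2X$. This follows from the Strichartz bound $\nabla f(u)\in L^{10/7}_{t,x}$, the Kato--Yajima estimate, and the Christ--Kiselev lemma \cite{CK}.

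We have $|W_\zeta|\lesssim r^{-1/2}$ and $|\partial_rW_\zeta|\lesssim(r+\lambda)^{-3/2}$. With \eqref{epspoint}, this gives
\[
r^2|F_r|\lesssim\delta_0\big(|\eps_r|+|\eps|/(r+\lambda)\big)\qquad\text{for }r\le r_0.
\]
By \eqref{equiv}, $\|\chi(2r/r_0)F\|_Y\le C\delta_0\|\eps\|_X+O(1)$. The rest of $F$ is bounded in $\dot H^1$. Apply Proposition~\ref{prop:smooth}(2) on $[t,t_0]$, absorb the term with $\delta_0$, and let $t\to0$.
\end{proof}

\subsection{Carleman estimates}

\begin{lem}\label{lem:carleman}
Let $\mathcal W(r)$ be smooth and real. Let $z\in C([t_1,t_2];H^1)$ have compact support, with $(P+\mathcal W)z\in L^2$. Let $\varphi$ be the sum of a real Lipschitz function of $t$ and a real smooth function of $r$, with $p=-\varphi_r>0$ on the support of $z$. Then $g=e^\varphi z$ satisfies
\begin{multline*}
\iint\Big(2p|g_r|^2-(p^2+p_r+\mathcal W)_r|g|^2\Big)\\
\le\iint\frac{e^{2\varphi}|(P+\mathcal W)z|^2+\varphi_t^2|g|^2}p+\sum_{t=t_1,t_2}\int e^{2\varphi}|z||z_r|\,dr.
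\end{multline*}
\end{lem}
\begin{proof}
We have
\[
e^\varphi(P+\mathcal W)z=Pg+2pg_r+(p^2+p_r+\mathcal W)g-i\varphi_tg.
\]
Multiply by $2\bar g_r$, take real parts, and integrate. By the momentum identity, which is justified by mollifying in $r$, the term $Pg$ contributes only the values of $\Im\int\bar gg_r=\Im\int e^{2\varphi}\bar zz_r$ at $t_1$ and $t_2$. Young's inequality gives the claim.
\end{proof}

We first spread the smallness of $\lambda$ to the parabolic scale.

\begin{lem}[Smallness near the origin]\label{lem:near}
Let $\tau$ be small, $\Theta\ge\tau^{-1/2}$, and $\lambda\le e^{-48\Theta}$ on $(0,\tau]$. Let $J=[t_1,3\tau/4]$, where either $t_1=\tau/4$, or $0<t_1\le\tau/4$ and $\|v(t_1)\|_{L^2(0,\sqrt\tau)}\le e^{-48\Theta}$. Then
\[
\|v\|_{L^2(J\times(0,\sqrt\tau/2))}+\|v_r\|_{L^2(J\times(\sqrt\tau/4,\sqrt\tau/2))}\lesssim\Theta^Ce^{-\Theta}.
\]
\end{lem}
\begin{proof}
Let $r_1=e^{-16\Theta}$, so that $\lambda\le r_1^3$. The region $r\le2r_1$ contributes $O(r_1)$ to the norm of $v$. Let $z=\eta(r/r_1)\tilde\chi(r/\sqrt\tau)v$, where $\tilde\chi$ is smooth, equals $1$ on $[0,0.9]$, and vanishes on $[1,\infty)$. We use Lemma~\ref{lem:carleman} with $\mathcal W=0$ and
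\[
\varphi=-\tfrac14\log r+\Theta\big((2-r/\sqrt\tau)^2-24\operatorname{dist}(t,J)/\tau\big).
\]
The time interval is $[\tau/8,7\tau/8]$ in the first case and $[t_1,7\tau/8]$ in the second.

For $r\le\sqrt\tau$, we have $p\ge\frac1{4r}+2\Theta\tau^{-1/2}$, and
\[
-(p^2+p_r)_r\ge-\tfrac38r^{-3}+8\Theta^2\tau^{-3/2},\qquad\varphi_t^2/p\le288\,\Theta\tau^{-3/2}.
\]
The term with $\varphi_t$ is therefore absorbed. By Hardy's inequality $\int r^{-3}|g|^2\le\int r^{-1}|g_r|^2$, what remains of the left side is at least $\frac1{16}\iint(r^{-1}|g_r|^2+r^{-3}|g|^2)$. For $r_1\le r\le r_0$, \eqref{epspoint} shows that $r^2|u|^4$ is small. So the term $-|u|^4z$ in $Pz$ is absorbed as well. We are left with the two commutators and the boundary terms.

For $r_1\le r\le2r_1$, \eqref{Wbounds} and \eqref{equiv} give
\[
|v|\lesssim r_1^{3/2}(1+\|\eps\|_X),\qquad\|v_r\|_{L^2(r_1,2r_1)}\lesssim r_1(1+\|\eps\|_X).
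\]
By Lemma~\ref{lem:X}, the inner commutator is bounded in $L^2_{t,r}$. On its support, $e^{2\varphi}/p\lesssim r_1^{1/2}e^{8\Theta}=1$, so it contributes $O(1)$. The outer commutator contributes $O(\Theta^Ce^{2.42\Theta})$.

Finally, $\int r^{-1/2}|z||z_r|\,dr\lesssim\|z\|^{1/2}$. Hence an endpoint outside $J$ contributes $O(e^{2\Theta})$. In the second case, the endpoint $t_1$ contributes $O(e^{8\Theta-24\Theta})$. Since $e^{2\varphi}\ge e^{4.5\Theta}$ on $J\times(0,\sqrt\tau/2)$, the lemma follows.
\end{proof}

\begin{lem}[Propagation of smallness]\label{lem:step}
There is an absolute constant $K\ge1$ with the following property. Let $R\ge1$, let $\Psi$ be large depending on $u$ and $R$, and let $\Psi^{-11/10}\le\tau\le\Psi^{-1}$. Suppose that $\lambda\le e^{-K\Psi}$ on $(0,\tau]$, and that
\[
\|v(t_1)\|_{L^2(0,\rho)}\le e^{-K\Psi}\qquad\text{for some }0<t_1\le\tau/4,\quad0\le\rho\le R.
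\]
Then there is $t_2\in(0,\tau]$ with $\|v(t_2)\|_{L^2(0,\rho+\Psi\tau/(640R))}\le e^{-\Psi/2}$.
\end{lem}
\begin{proof}
Let $c=8R/\tau$ and $a=\Psi/c$, so that $a\ge\Psi^{-1/10}/(8R)$. We will gain the distance $a/40$, which is twice the stated one. If $\rho<\sqrt\tau$, we replace $(t_1,\rho)$ by $(\tau/4,0)$; this costs at most $\sqrt\tau\le a/80$. In either case, Lemma~\ref{lem:near} applies with $\Theta=K\Psi/48$.

\textbf{Step 1.} We pass to self-similar variables in a moving frame. Let $\mathsf t_*=\Psi/c^2$, and let $\mathsf t=t-t_1+\mathsf t_*/1600$ range over $[\mathsf t_*/1600,\tau/2]$. Then $t\in[t_1,3\tau/4]$. Define $x$ and $\tilde v$ by
\[
r=\rho-\tfrac a{40}-c\,\mathsf t+\sqrt{\mathsf t}\,x,\qquad v=\mathsf t^{-1/4}e^{i(x^2/8-cr/2-c^2\mathsf t/4)}\,\tilde v(\varsigma,x),\qquad\varsigma=\log\mathsf t.
\]
A direct computation gives
\[
(i\partial_\varsigma+\partial_x^2+x^2/16)\tilde v=-\mathsf t|u|^4\tilde v.
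\]
With $y=x/\sqrt\Psi$ and $\xi=\sqrt{\mathsf t/\mathsf t_*}\ge1/40$, we have $r=\rho+a(y\xi-\xi^2-\frac1{40})$. This implies the following.
\begin{itemize}
\item[(a)] At the initial time, $r\ge\rho$ implies $y\ge1$.
\item[(b)] At the final time, $y\le2$ implies $r<0$.
\item[(c)] If $\frac15\le\xi\le\frac13$ and $r\le\rho+\frac a{40}$, then $y\le\frac12$.
\item[(d)] If $r>0$, then $y\ge-320R^2\Psi^{1/10}$.
\end{itemize}

\textbf{Step 2.} Fix a smooth function $\mathsf p$ on $(-\infty,2]$ with bounded support, such that $0\le\mathsf p\le5$, $\mathsf p'\le1/200$, and $\mathsf p(y)=3-y$ on $[-1,2]$. Let
\[
\varphi(x)=\Psi\int_y^1\big(\mathsf p(y')+\Psi^{-1/5}\big)\,dy',\qquad p=-\varphi_x\ge1.
\]
Considering $y\le-1$ and $-1\le y\le2$ separately, we find
\[
-\Big(p^2+p_x+\frac{x^2}{16}\Big)_x=\sqrt\Psi\Big(-2(\mathsf p+\Psi^{-1/5})\mathsf p'-\frac y8\Big)-\frac{\mathsf p''}{\sqrt\Psi}\ge\frac{\sqrt\Psi}{20}.
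\]
Moreover, $\varphi\le0$ for $y\ge1$, and $\varphi\ge\Psi$ for $y\le\frac12$. By (d), $\varphi\le C_0\Psi$ on $r>0$, for an absolute constant $C_0\ge1$. We take $K=48C_0$, so that $\Theta=C_0\Psi$.

\textbf{Step 3.} We apply Lemma~\ref{lem:carleman} in the variables $(\varsigma,x)$, with $\mathcal W=x^2/16$, to
\[
z=\eta(4r/\sqrt\tau)(1-\eta(y))\,\tilde v.
\]
On its support, $\mathsf t|u|^4\lesssim\tau/r^2\lesssim1$, so the potential is absorbed. All Jacobians and all derivatives of the cutoffs and of the phase are at most $\Psi^C$.

The commutator on $1\le y\le2$ contributes at most $\Psi^C$, because $\varphi\le0$ there. So does the commutator on $\sqrt\tau/4\le r\le\sqrt\tau/2$, by Lemma~\ref{lem:near}. The final boundary term vanishes by (b). The initial one is at most $\Psi^C(1+e^{(2C_0-K)\Psi})$, by (a) and the hypothesis. Hence $\iint e^{2\varphi}|z|^2\le\Psi^C$.

By (c), and by Lemma~\ref{lem:near} for $r\le\sqrt\tau/2$, the $L^2$ norm of $v$ on $\{\frac15\le\xi\le\frac13,\ 0<r<\rho+\frac a{40}\}$ is at most $\Psi^Ce^{-\Psi}$. The time interval here has length at least $\Psi^{-C}$, so it contains a suitable $t_2$.
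\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $M(\tau)=-\log\sup_{(0,\tau]}\lambda$, and suppose that $\int_0^{t_0}M=\infty$. For large $j$, put
\[
\tau_j=4^{-j},\qquad\Psi_j=\min\big(M(\tau_j)/K,\,4^j\big).
\]
Then $\Psi_j$ is nondecreasing, $\Psi_j\to\infty$, and $\sum\Psi_j\tau_j=\infty$.

We thin out this sequence. Group the indices according to the integer $n$ with $(2K)^n\le\Psi_j<(2K)^{n+1}$. The sum over a group is comparable to its first term, so we keep only the first index of each group. We then keep one parity of $n$ for which the sum still diverges. Finally, we discard the indices with $\Psi_j\tau_j<\Psi_j^{-1/10}$, whose total contribution is finite. The remaining indices satisfy $\Psi_j^{-11/10}\le\tau_j\le\Psi_j^{-1}$ and $\sum\Psi_j\tau_j=\infty$. For any two of them with $j<j'$,
\begin{equation}\label{chain}
\Psi_{j'}\ge2K\Psi_j,\qquad\tau_{j'}\le\tau_j/4.
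\end{equation}

Fix $R\ge1$ and a large remaining index $j$. Choose a remaining index $j'$ such that the sum of $\Psi_i\tau_i$ over the remaining $i\in[j,j']$ exceeds $640R^2$. Apply Lemma~\ref{lem:step} along these indices in decreasing order, starting from $\rho=0$ and stopping once $\rho\ge R$. By \eqref{chain}, each conclusion supplies the next hypothesis. We obtain a time $t\le\tau_j$ with
\[
\|v(t)\|_{L^2(0,R)}\le e^{-\Psi_j/2}.
\]

Since $u$ is bounded in $H^1$ and $\partial_tu$ is bounded in $H^{-1}$, the solution has a limit $u^*$ in $L^2(\R^3)$ as $t\to0$. Letting $j\to\infty$ and then $R\to\infty$, we get $u^*=0$. By mass conservation $u\equiv0$, which contradicts \eqref{tube}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGHH} S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn, and H.~Holden, \emph{Solvable Models in Quantum Mechanics}, Springer, 1988.
\bibitem{CW} T.~Cazenave and F.~B. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, \emph{Nonlinear Anal.} 14 (1990), 807--836.
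\bibitem{CGNT} S.-M. Chang, S.~Gustafson, K.~Nakanishi, and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007), 1070--1111.
\bibitem{CK} M.~Christ and A.~Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001), 409--425.
\bibitem{Datchev} K.~Datchev, Quantitative limiting absorption principle in the semiclassical limit, \emph{Geom. Funct. Anal.} 24 (2014), 740--747.
\bibitem{DM} T.~Duyckaerts and F.~Merle, Dynamic of threshold solutions for energy-critical NLS, \emph{Geom. Funct. Anal.} 18 (2009), 1787--1840.
\bibitem{EKPV} L.~Escauriaza, C.~E. Kenig, G.~Ponce, and L.~Vega, On uniqueness properties of solutions of Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 31 (2006), 1811--1823.
\bibitem{JKKK} U.~Jeong, K.~Kim, T.~Kim, and S.~Kwon, Classification of single-bubble blow-up solutions for Calogero--Moser derivative nonlinear Schr\"odinger equation, preprint arXiv:2601.07410, 2026.
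\bibitem{KY} T.~Kato and K.~Yajima, Some examples of smooth operators and the associated smoothing effect, \emph{Rev. Math. Phys.} 1 (1989), 481--496.
\bibitem{KM} C.~E. Kenig and F.~Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006), 645--675.
\bibitem{KPV} C.~E. Kenig, G.~Ponce, and L.~Vega, On unique continuation for nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 56 (2003), 1247--1262.
\bibitem{Kim2} T.~Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, preprint arXiv:2610.26111, 2026.
\bibitem{Kim} T.~Kim, Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation, preprint arXiv:2610.26127, 2026.
\bibitem{Koosis} P.~Koosis, \emph{The Logarithmic Integral I}, Cambridge University Press, 1988.
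\bibitem{OP} C.~Ortoleva and G.~Perelman, Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$, \emph{Algebra i Analiz} 25 (2013), no.~2, 162--192.
\bibitem{Schmid} T.~Schmid, Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation, \emph{Calc. Var. Partial Differential Equations} 65 (2026), Paper No.~69.
\end{thebibliography}

\end{document}
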